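\documentclass[a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\DeclareMathOperator{\card}{card}
\allowdisplaybreaks
\begin{document}

\title{Planar convex bodies whose translates alone\\
force discrepancy of order $N^{1/4}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $C$ be a planar convex body. By a theorem of J. Beck and H. Montgomery, any
$N$ points in the torus have discrepancy at least $c\,N^{1/4}$ with respect to
the translated, rotated and dilated copies of $C$. It has been an open question
whether a single size is enough. We drop the dilations and the rotations, and
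consider
\[
D_C(t):=\card\big((\mathcal{P}+\mathbb{Z}^2)\cap(C+t)\big)-N|C|\ ,
\qquad t\in\mathbb{T}^2\ ,
\]
where $\mathcal{P}$ consists of $N$ points of $[0,1)^2$. We call $C$
\emph{forcing} if $\Vert D_C\Vert_{L^2(\mathbb{T}^2)}\geq c\,N^{1/4}$ for every
$N$ and every $\mathcal{P}$.

We characterize the forcing bodies among those bounded by finitely many
positively curved smooth arcs and pairwise non-parallel segments. Such a body is
forcing if and only if a certain sum of Fresnel integrals, built from the radii
of curvature in opposite directions, stays away from zero. The same criterion
holds for the supremum norm. The half-disc and the Reuleaux polygons are
forcing, and the optimal discrepancy for their translates has exact order
$N^{1/4}$. No smooth body with positive curvature is forcing: for every large
$N$ there are $N$ points with $\sup_t|D_C(t)|\leq c\,N^{1/4}\log^{-1/720}N$.
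\end{abstract}

\section{Introduction}

Let $\mathbb{T}^2=\mathbb{R}^2/\mathbb{Z}^2$. By a \emph{distribution} of $N$
points we mean a finite sequence $\mathcal{P}=\{x_j\}_{j=1}^N$ in $[0,1)^2$,
extended periodically to the plane. Its \emph{discrepancy} with respect to the
translates of a convex body $C\subset\mathbb{R}^2$ of area $|C|$ is the function
\[
D_C(t):=\sum_{j=1}^N\sum_{m\in\mathbb{Z}^2}\chi_{C+t}(x_j+m)-N|C|\ ,
\qquad t\in\mathbb{T}^2\ .
\]
The theory of irregularities of distribution asks how small such functions can
be made by a good choice of the points; see \cite{BC,MatBook,Mon}.

We write $e(x):=e^{2\pi ix}$, and $\Vert x\Vert$ for the distance from
$x\in\mathbb{R}$ to $\mathbb{Z}$. The letters $c,c_1,\ldots$ stand for positive
constants, not always the same, which may depend on $C$.

\bigskip

K. Roth \cite{Roth} showed that the discrepancy with respect to axis-parallel
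rectangles is at least $c\log^{1/2}N$. W. Schmidt \cite{Sch} found that for
discs of variable radius it is at least a power of $N$. The sharp mean square
estimate is due to J. Beck \cite{BeckI} and H. Montgomery \cite[Chapter 6]{Mon}:
for a convex body $C$ of diameter less than one, every distribution of $N$
points satisfies
\begin{equation}
\int_0^1\int_{SO(2)}\Vert D_{\rho\sigma(C)}\Vert_{L^2(\mathbb{T}^2)}^2
\ d\sigma\,d\rho\geq c\ N^{1/2}\ . \label{bm}
\end{equation}
Three averages appear in (\ref{bm}), and one would like to know which of them
are needed.

The role of the rotations has been studied in depth, starting with J. Beck
\cite{BeckII}. Without them the order of growth depends on the shape of $C$.
L. Brandolini and G. Travaglini \cite{BT} proved that it is still $N^{1/2}$ if
$\partial C$ is of class $\mathcal{C}^2$, and T. Beretti \cite{Ber} proved that
in general there is no single order of growth. For higher dimensions see
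\cite{BBM,BCT}.

These results all keep the dilations, and the reason is visible in the Parseval
identity
\begin{equation}
\Vert D_C\Vert_{L^2(\mathbb{T}^2)}^2
=\sum_{0\neq k\in\mathbb{Z}^2}|\widehat{\chi_C}(k)|^2\,|S(k)|^2\ ,
\qquad S(k):=\sum_{j=1}^Ne(k\cdot x_j)\ , \label{pars}
\end{equation}
where $\widehat{\chi_C}(\xi):=\int_Ce(-\xi\cdot x)\,dx$. The function
$\widehat{\chi_C}$ oscillates and may vanish just where $S(k)$ is large. The
dilations average its zeros away. H. Montgomery \cite[Chapter 6]{Mon} showed
that for discs the two radii $1/4$ and $1/2$ suffice. D. Bilyk, M. Mastrianni
and S. Steinerberger \cite[Section 1.2]{BMS} record as open, for discs on the
torus and for other convex sets, the question whether a single size already
produces large discrepancy. They prove that it does for spherical caps of
certain special radii.

Here we answer this question for the translates of a piecewise smooth planar
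convex body. The answer depends on the body.

\section{Forcing convex bodies}

Taking the infimum over all distributions of $N$ points, let
\[
\Delta_2(C,N):=\inf\Vert D_C\Vert_{L^2(\mathbb{T}^2)}\ ,\qquad
\Delta_\infty(C,N):=\inf\,\sup_t|D_C(t)|\ .
\]
It follows from a theorem of J. Matou\v{s}ek \cite{Mat} (see Lemma
\ref{approx} below) that every planar convex body satisfies
\begin{equation}
\Delta_2(C,N)\leq\Delta_\infty(C,N)\leq c\ N^{1/4}\ . \label{upper}
\end{equation}
We say that $C$ is \emph{forcing} if $\Delta_2(C,N)\geq c_1\,N^{1/4}$ for every
$N\geq1$. To our knowledge no forcing convex body was previously known.

For the integer lattice there is a related result. L. Parnovski and A. Sobolev
\cite{PS} proved that the number of integer points in a randomly translated
disc of large radius $\rho$ has variance at least $c\,\rho$. The two boundary
points with normals $\pm\xi$ contribute to the Fourier transform with a phase
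shift, so they cannot cancel both at $\xi$ and at $2\xi$. The same phase shift
enters our lower bound. By itself it is not enough for arbitrary distributions,
and the disc turns out not to be forcing.

A Reuleaux triangle behaves differently. Of two opposite normals, one belongs to
an arc and the other to a corner, so there is no cancellation except near six
directions. The behaviour near these directions is described by Fresnel
integrals. This leads to the following definitions.

\bigskip

Let $\mathfrak{C}$ be the family of planar convex bodies such that

(i) the boundary is a finite union of closed arcs, each of which is either a
segment (a \emph{side}) or a $\mathcal{C}^3$ arc whose curvature is positive,
endpoints included;

(ii) no two sides have opposite outward normals.

Let $C\in\mathfrak{C}$. We write $\Theta:=(\cos\theta,\sin\theta)$ and
$\Theta^\perp:=(-\sin\theta,\cos\theta)$. Let $\Sigma$ be the set of angles
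$\theta$ such that $\pm\Theta$ is normal to one of the arcs at one of its
endpoints. This set is $\pi$-periodic and finite modulo $\pi$. For
$\theta\notin\Sigma$ let $R(\theta)$ be the radius of curvature at the boundary
point with outward normal $\Theta$, where $R(\theta):=0$ if this point is a
corner. The one-sided limits $R^\pm(\theta):=R(\theta\pm0)$ exist for every
$\theta$. For $R>0$ and $s\in\mathbb{R}$ let
\[
F(R,s):=R\int_0^{+\infty}e^{\pi iR(y^2-2sy)}\ dy\ ,\qquad F(0,s):=0\ ,
\]
and put
\[
A_\theta(s):=F(R^+(\theta),s)+F(R^-(\theta),-s)\ ,\qquad
G_\theta(s):=A_\theta(s)-\overline{A_{\theta+\pi}(s)}\ .
\]

\begin{definition}
A body $C\in\mathfrak{C}$ is \emph{resonant} if
$\ \inf_{\theta,s}|G_\theta(s)|=0$. We denote the family of resonant bodies by
$\mathfrak{R}$.
\end{definition}

\section{Statements of the results}

The characterization is as follows.

\begin{theorem}
\label{main}For $C\in\mathfrak{C}$ the following are equivalent:

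(1) $C$ is forcing;

(2) $\Delta_\infty(C,N)\geq c\ N^{1/4}$ for every $N\geq1$;

(3) $C\notin\mathfrak{R}$.

\noindent When they hold, both $\Delta_2(C,N)$ and $\Delta_\infty(C,N)$ have
exact order $N^{1/4}$.
\end{theorem}

Resonance can occur in only two ways.

\begin{lemma}
\label{types}A body $C\in\mathfrak{C}$ is resonant if and only if at least one
of the following holds:

(a) $R^+(\theta)=R^+(\theta+\pi)$ or $R^-(\theta)=R^-(\theta+\pi)$ for some
$\theta$;

(b) $G_\theta(s)=0$ for some $\theta\in\Sigma$ and some $s\neq0$.
\end{lemma}

Clearly (1) implies (2). In view of (\ref{upper}), Theorem \ref{main} then
follows from the next two propositions. The first holds for each individual size
and orientation.

\begin{proposition}
\label{lower}Let $C\in\mathfrak{C}\setminus\mathfrak{R}$. There exists $c>0$
such that for every distribution of $N\geq1$ points, every $\rho\geq N^{-1/2}$
and every $\sigma\in SO(2)$,
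\[
\Vert D_{\rho\sigma(C)}\Vert_{L^2(\mathbb{T}^2)}\geq c\ \rho^{1/2}N^{1/4}\ .
\]
\end{proposition}

\begin{proposition}
\label{small}Let $C\in\mathfrak{R}$. Then, for infinitely many $N$,
\begin{equation}
\Delta_\infty(C,N)\leq c\ N^{1/4}\log^{-1/720}N\ . \label{saving}
\end{equation}
If $C$ satisfies condition (a) of Lemma \ref{types}, then (\ref{saving}) holds
for every large $N$.
\end{proposition}

The criterion is easy to apply.

\begin{corollary}
\label{examples}The half-disc and the Reuleaux polygons are forcing. So are the
outer parallel bodies of a Reuleaux polygon at small distance, which have no
corners.
\end{corollary}

\begin{corollary}
\label{ovals}A convex body with $\mathcal{C}^3$ boundary and positive curvature,
symmetric or not, satisfies (\ref{saving}) for every large $N$. In particular,
one radius is never enough for discs.
\end{corollary}

Proposition \ref{lower} rests on two lemmas about the \emph{Bohr sets}
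\[
\mathcal{B}(w_1,\ldots,w_J;\eta):=\left\{\xi\in\mathbb{R}^2:
\Vert\xi\cdot w_j\Vert\leq\eta\ \text{ for }1\leq j\leq J\right\}\ ,
\]
where $w_j\in\mathbb{R}^2$ and $0<\eta\leq1/2$.

\begin{lemma}
\label{bohr}If $C\in\mathfrak{C}\setminus\mathfrak{R}$, there is a Bohr set
$\mathcal{B}$ such that
\begin{equation}
|\widehat{\chi_C}(\xi)|\geq c\ (1+|\xi|)^{-3/2}\qquad
\text{for every }\xi\in\mathcal{B}\ . \label{decay}
\end{equation}
\end{lemma}

\begin{lemma}
\label{cassels}Let $\mathcal{B}=\mathcal{B}(w_1,\ldots,w_J;\eta)$. For every
positive integer $L$ and every distribution of $N$ points,
\[
\sum_{k\in\mathbb{Z}^2\cap\mathcal{B}\cap(-L,L)^2}|S(k)|^2\geq\eta^JL^2N\ .
\]
\end{lemma}

Without the restriction to $\mathcal{B}$, Lemma \ref{cassels} is the inequality
of J. Cassels and H. Montgomery, see \cite[Chapter 5, Theorem 12]{Mon}.

\section{Notation and preliminary arguments}

Let $C\in\mathfrak{C}$. The points of $C$ at which $x\cdot\Theta$ is largest
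form a segment, with midpoint $p(\theta)$ and length $\ell(\theta)\geq0$. We put
\[
v(\theta):=\tfrac12\,\ell(\theta)\,\Theta^\perp\ ,\qquad
w(\theta):=p(\theta)-p(\theta+\pi)\ .
\]
By (ii), at least one of $\ell(\theta)$ and $\ell(\theta+\pi)$ is zero. On each
interval of the complement of $\Sigma$ we have $\ell(\theta)=0$ and
$p'(\theta)=R(\theta)\Theta^\perp$. On such an interval $R$ is Lipschitz, and it
is either identically zero or bounded below by a positive constant.

Completing the square, we get
\begin{equation}
F(R,s)=\sqrt R\ e^{-\pi iRs^2}\left(\frac12\,e^{\pi i/4}
+\int_0^{s\sqrt R}e^{\pi iy^2}\ dy\right)\ . \label{fresnel}
\end{equation}
Thus $|F(R,s)|\leq c\sqrt R$, and $G_\theta$ is Lipschitz on bounded intervals,
uniformly in $\theta$. We also have $G_{\theta+\pi}=-\overline{G_\theta}$ and
\begin{equation}
\lim_{s\rightarrow\pm\infty}|A_\theta(s)|=\sqrt{R^\pm(\theta)}\ .
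\label{limits}
\end{equation}
Since $G_\theta(0)$ is a combination of $e^{\pi i/4}$ and $-e^{-\pi i/4}$ with
non-negative coefficients,
\begin{equation}
\operatorname{Im}G_\theta(0)\geq|G_\theta(0)|/\sqrt2\ , \label{imag}
\end{equation}
and $G_\theta(0)=0$ only if $R^\pm(\theta)=R^\pm(\theta+\pi)=0$. If
$\theta\notin\Sigma$, then
\begin{equation}
A_\theta(s)=\sqrt{R(\theta)}\ e^{\pi i/4-\pi iR(\theta)s^2}\ ,\qquad
\min_s|G_\theta(s)|=\left|\sqrt{R(\theta)}-\sqrt{R(\theta+\pi)}\right|\ .
\label{regular}
\end{equation}
Indeed, the two terms of $G_\theta(s)$ have the same argument when
$(R(\theta)+R(\theta+\pi))s^2=1/2$.

The next lemma relates these functions to $\widehat{\chi_C}$.

\begin{lemma}
\label{asym}Let $\ell(\theta+\pi)=0$ and write $v=v(\theta)$, $w=w(\theta)$. Let
\[
\xi=a\,\Theta+s\sqrt a\ \Theta^\perp\ ,\qquad
\max(1,2|s|)\leq Y\leq a^{1/10}\ ,
\]
and assume that no $\phi\in\Sigma$ satisfies $0<|\phi-\theta|<Y/\sqrt a$. Then
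\[
2\pi a^{3/2}\,|\widehat{\chi_C}(\xi)|=|\mathcal{M}|+\mathcal{O}(1/Y)\ ,
\]
where the implied constant depends only on $C$, and
\begin{align*}
\mathcal{M}:={}&e(-\xi\cdot v)\,F(R^+(\theta),s)+e(\xi\cdot v)\,F(R^-(\theta),-s)\\
&-e(\xi\cdot w)\,\overline{A_{\theta+\pi}(s)}
+\frac{\sin(2\pi\xi\cdot v)}{\pi s}\ .
\end{align*}
For $s=0$ the last term means $\ell(\theta)\sqrt a$.
\end{lemma}

\begin{proof}
Let $b:=s\sqrt a$ and $T:=Y/\sqrt a$, so that $T\leq a^{-2/5}$ and
$|b|\leq aT/2$. The argument $\vartheta$ of $\xi$ satisfies
$|\vartheta-\theta|\leq T/2$. Let $\nu=(\cos\phi,\sin\phi)$ be the outward
normal at $z\in\partial C$, and let $dz$ denote arc length. The divergence
theorem gives
\begin{equation}
-2\pi i\,a^{3/2}\,\widehat{\chi_C}(\xi)
=\frac{a^2}{|\xi|^2}\cdot\frac1{\sqrt a}
\int_{\partial C}e(-\xi\cdot z)\,(\xi\cdot\nu)\ dz\ . \label{green}
\end{equation}
The second factor is $\mathcal{O}(\sqrt a)$ and
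$a^2/|\xi|^2=1+\mathcal{O}(T^2)$. Since $\sqrt a\,T^2\leq1/Y$, we may replace
the first factor by $1$.

Consider first the two arcs (possibly reduced to points) on which $\phi$ is at
distance at least $T$ from $\theta$ and $\theta+\pi$. There
\[
e(-\xi\cdot z)\,(\xi\cdot\nu)\ dz
=\frac1{2\pi i}\cot(\phi-\vartheta)\ d\,e(-\xi\cdot z)\ ,
\]
and $\cot(\phi-\vartheta)$ is monotone and bounded by $2/T$ on each arc. After
an integration by parts, their contribution is
$\mathcal{O}(1/(T\sqrt a))=\mathcal{O}(1/Y)$.

The side with normal $\Theta$, if there is one, contributes
\[
\sqrt a\ e(-\xi\cdot p(\theta))\,\frac{\sin(\pi b\,\ell(\theta))}{\pi b}
=e(-\xi\cdot p(\theta))\,\frac{\sin(2\pi\xi\cdot v)}{\pi s}\ .
\]

For $\phi=\theta+\tau$ with $0<\tau<T$ we have $z=p(\theta+\tau)$,
$dz=(R^++\mathcal{O}(T))\,d\tau$ and $\xi\cdot\nu=a(1+\mathcal{O}(T^2))$, where
$R^+=R^+(\theta)$. Moreover
\begin{align*}
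\xi\cdot(z-p(\theta)-v)&=\int_0^\tau R(\theta+u)(b\cos u-a\sin u)\ du\\
&=R^+\left(b\tau-\frac{a\tau^2}2\right)+\mathcal{O}(aT^3)\ .
\end{align*}
With $y=\tau\sqrt a$, this part therefore contributes
\[
e(-\xi\cdot(p(\theta)+v))\ R^+\int_0^Ye^{\pi iR^+(y^2-2sy)}\ dy
+\mathcal{O}\left(a^{3/2}T^4+\sqrt a\,T^2\right)\ .
\]
The error is $\mathcal{O}(a^{-1/10})=\mathcal{O}(1/Y)$. Since $Y\geq2|s|$, an
integration by parts shows that extending the integral to $+\infty$ costs a
further $\mathcal{O}(1/Y)$. We obtain
$e(-\xi\cdot(p(\theta)+v))F(R^+(\theta),s)$. In the same way $-T<\tau<0$ gives
$e(-\xi\cdot(p(\theta)-v))F(R^-(\theta),-s)$.

Finally, the vector $-\xi$ has the same coordinates $a,s$ with respect to
$\theta+\pi$. Applying the above computation to it and conjugating, we see that
the part $|\phi-\theta-\pi|<T$ gives
$-e(-\xi\cdot p(\theta+\pi))\overline{A_{\theta+\pi}(s)}+\mathcal{O}(1/Y)$.
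Hence (\ref{green}) equals $e(-\xi\cdot p(\theta))\,\mathcal{M}+\mathcal{O}(1/Y)$.
\end{proof}

We shall mostly use Lemma \ref{asym} through the relation
\begin{equation}
\mathcal{M}=G_\theta(s)+\frac{\sin(2\pi\xi\cdot v)}{\pi s}
+\mathcal{O}\left(\Vert\xi\cdot v\Vert+\Vert\xi\cdot w\Vert\right)\ .
\label{aligned}
\end{equation}

\section{Proofs}

\begin{proof}[Proof of Lemma \ref{types}]
By (\ref{regular}), condition (a) holds if and only if the infimum of
$|G_\theta(s)|$ over $\theta\notin\Sigma$ and $s\in\mathbb{R}$ is zero. So each
of (a) and (b) implies resonance. Conversely, let $C$ be resonant and let (a)
fail. Then $\inf_s|G_\theta(s)|=0$ for some $\theta\in\Sigma$. By
(\ref{limits}), $|G_\theta(s)|$ is bounded below for large $|s|$, so $G_\theta$
has a real zero. This zero is not $s=0$, because the four radii
$R^\pm(\theta)$, $R^\pm(\theta+\pi)$ do not all vanish.
\end{proof}

\begin{proof}[Proof of Lemma \ref{bohr}]
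Let $\gamma:=\inf_{\theta,s}|G_\theta(s)|>0$. Choose $Y_0\geq1$ so that the
error term of Lemma \ref{asym} is at most $\gamma/8$ whenever $Y\geq Y_0$. We
start with the Bohr set defined by the finitely many vectors $v(\theta)$,
$w(\theta)$ with $\theta\in\Sigma$, and by a small $\eta$. Let $\xi$ belong to
this set, with $|\xi|\geq\rho_0$, where $\rho_0$ is large in terms of $Y_0$ and
$\Sigma$.

\noindent\emph{Case 1:} the argument $\theta$ of $\xi$ is at distance at least
$Y_0|\xi|^{-1/2}$ from $\Sigma$.

\noindent We apply Lemma \ref{asym} with $a=|\xi|$, $s=0$ and $Y=Y_0$. By
(\ref{regular}),
\[
|\mathcal{M}|\geq\left|\sqrt{R(\theta)}-\sqrt{R(\theta+\pi)}\right|\geq\gamma\ .
\]

\noindent\emph{Case 2:} the argument of $\xi$ is within $Y_0|\xi|^{-1/2}$ of
some $\theta\in\Sigma$.

\noindent Replacing $\xi$ by $-\xi$ if necessary, we may assume that
$\ell(\theta+\pi)=0$. We have $\xi=a\Theta+s\sqrt a\,\Theta^\perp$ with
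$|\xi|/2\leq a\leq|\xi|$ and $|s|\leq2Y_0$, and Lemma \ref{asym} applies with
$Y=4Y_0$. By (\ref{imag}) there is $s_0>0$, depending only on $C$, such that
$\operatorname{Im}G_\theta(s)\geq\gamma/2$ for $|s|\leq s_0$. The second term on
the right of (\ref{aligned}) may be very large, but it is real. Hence
\[
|\mathcal{M}|\geq\operatorname{Im}\mathcal{M}\geq\gamma/2-c\,\eta
\qquad\text{if }|s|\leq s_0\ .
\]
For $|s|>s_0$ that term has modulus at most $2\eta/s_0$, and
\[
|\mathcal{M}|\geq\gamma-2\eta/s_0-c\,\eta\ .
\]
Thus $|\mathcal{M}|\geq\gamma/4$ if $\eta$ is small enough.

In both cases $2\pi|\xi|^{3/2}|\widehat{\chi_C}(\xi)|\geq\gamma/8$. It remains
to deal with $|\xi|<\rho_0$. We add the vectors $(1/(2\rho_0),0)$ and
$(0,1/(2\rho_0))$ to those defining the Bohr set. Then each of its points with
$|\xi|<\rho_0$ satisfies $|\xi|\leq3\rho_0\eta$. Since $\rho_0$ does not depend
on $\eta$, we may decrease $\eta$ so that $|\widehat{\chi_C}(\xi)|\geq|C|/2$ at
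these points.
\end{proof}

\begin{proof}[Proof of Lemma \ref{cassels}]
The periodic function $\psi(x):=\max(0,1-\Vert x\Vert/\eta)$ has non-negative,
summable Fourier coefficients, and $\widehat\psi(0)=\eta$. Let $\Phi\geq0$ be
the product Fej\'er kernel on $\mathbb{T}^2$ with $\Phi(0)=L^2$. Its Fourier
coefficients lie in $[0,1]$ and vanish outside $(-L,L)^2$. The sum in the
statement is therefore at least
\begin{align*}
&\sum_{k\in\mathbb{Z}^2}\widehat\Phi(k)\,|S(k)|^2\prod_{j=1}^J\psi(k\cdot w_j)\\
&\qquad=\sum_{m\in\mathbb{Z}^J}\ \prod_{j=1}^J\widehat\psi(m_j)
\sum_{i,i'=1}^N\Phi\Big(x_i-x_{i'}+\sum_{j=1}^Jm_jw_j\Big)\ .
\end{align*}
All terms on the right are non-negative, and those with $m=0$ and $i=i'$ add up
to $\eta^JL^2N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
Let $\mathcal{B}(w_1,\ldots,w_J;\eta)$ be given by Lemma \ref{bohr}. We have
$\widehat{\chi_{\rho\sigma(C)}}(k)=\rho^2\,\widehat{\chi_C}(\rho\sigma^{-1}k)$,
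and $\rho\sigma^{-1}k$ lies in this set precisely when
$k\in\mathcal{B}(\rho\sigma w_1,\ldots,\rho\sigma w_J;\eta)$. We apply Lemma
\ref{cassels} to the latter set, with $L:=\lceil(2N\eta^{-J})^{1/2}\rceil$. The
term $k=0$ equals $N^2$, so the other terms add up to at least $N^2$. Since
$\rho N^{1/2}\geq1$, (\ref{pars}) and (\ref{decay}) give
\[
\Vert D_{\rho\sigma(C)}\Vert_{L^2(\mathbb{T}^2)}^2
\geq c\ \rho^4(1+\rho L)^{-3}N^2\geq c_1\ \rho N^{1/2}\ .
\]
\end{proof}

The proof of Proposition \ref{small} has two steps. We first build a probability
density which has most of its mass on a set of small area, and yet gives almost
the right mass to every translate of $C$. We then replace it by $N$ points. These
are closer to each other than evenly spread points would be, and this produces
the saving.

The density is a Riesz product. Its frequencies lie near a parabola and are very
lacunary, a device which goes back to A. S\'ark\"ozy's construction of planar
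sets with no distance near an integer \cite{Sar}. Given $\kappa>0$ and a large
$N$, let
\[
t_j:=(\log N)^{-2\cdot5^j}\ ,\qquad a_j:=t_jN^{1/2}\qquad(j\geq1)\ ,
\]
and let $n$ be the largest integer with $t_n\geq N^{-\kappa}$. Then
$t_{j+1}=t_j^5$, and $5^n$ has the order of $\log N/\log\log N$.

We need the following result on simultaneous approximation; see J. Maynard
\cite{May} and the references there. For every $r$ there is
$\beta\in(0,1]$ such that, if $g_1,\ldots,g_r$ are real polynomials of degree at
most two with $g_i(0)=0$, then for every large $x$ some integer $1\leq q\leq x$
satisfies $\max_i\Vert g_i(q)\Vert\leq x^{-\beta}$. When the $g_i$ are monomials
it follows that
\begin{equation}
\max_i\Vert g_i(q)\Vert\leq q^{-\beta}\qquad\text{for infinitely many }q\ .
\label{dioph}
\end{equation}
Indeed, if the same $q$ serves for arbitrarily large $x$, then every $g_i(q)$ is
an integer and all multiples of $q$ satisfy (\ref{dioph}).

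\begin{lemma}
\label{freq}Let $C\in\mathfrak{R}$. There is $\kappa\in(0,1/50]$ with the
following property. For infinitely many $N$, and for every large $N$ under
condition (a), there exist $k_1,\ldots,k_n\in\mathbb{Z}^2$ with
$a_j/2\leq|k_j|\leq2a_j$ such that
\begin{equation}
|\widehat{\chi_C}(k)|\leq c\ N^{-3/4}\log^{-5}N\ ,\qquad
\left|\int_{\partial C}e(k\cdot z)\ dz\right|\leq c\ N^{-1/5} \label{kbounds}
\end{equation}
whenever $k=\sum_j\varepsilon_jk_j$ with $\varepsilon_j\in\{0,\pm1\}$ not all
zero.
\end{lemma}

\begin{proof}
Since $\kappa\leq1/50$, for $j\leq n$ we have $a_j\geq N^{12/25}$ and
$t_j^2\geq N^{-1/25}$. We shall find a number $s\neq0$ independent of $N$, an
angle $\theta$ with $\ell(\theta+\pi)=0$, and integer vectors $k_j$ such that
\begin{align}
&\text{no }\phi\in\Sigma\text{ satisfies }0<|\phi-\theta|<N^{-1/10}\ ,
\label{c1}\\
&k_j\cdot\Theta=a_j\left(1+\mathcal{O}(t_j^2)\right)\ ,\qquad
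k_j\cdot\Theta^\perp=\sqrt{a_j}\left(s+\mathcal{O}(t_j^2)\right)\ , \label{c2}
\end{align}
and, except in Case 1 below,
\begin{equation}
|G_\theta(s)|+\Vert k_j\cdot v(\theta)\Vert+\Vert k_j\cdot w(\theta)\Vert
\leq c\ t_j^2\ . \label{c3}
\end{equation}
Under condition (a) we take $\kappa=1/50$ and assume that
$R^+(\theta_0)=R^+(\theta_0+\pi)=R_0$, the case of $R^-$ being symmetric.

\noindent\emph{Case 1:} (a) holds with $R_0=0$.

\noindent We fix $\theta\notin\Sigma$ slightly larger than $\theta_0$, so that
$R(\theta)=R(\theta+\pi)=0$. We take $s=1$ and let $k_j$ be an integer point
nearest to $a_j\Theta+s\sqrt{a_j}\,\Theta^\perp$.

\noindent\emph{Case 2:} (a) holds with $R_0>0$.

\noindent Let $s:=1/(2\sqrt{R_0})$ and
$I:=[\theta_0+N^{-1/10},\theta_0+2N^{-1/10}]$. Every $\theta\in I$ satisfies
(\ref{c1}) and $\ell(\theta)=\ell(\theta+\pi)=0$, and (\ref{regular}) gives
$|G_\theta(s)|\leq c\,N^{-1/10}$. Since
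$w'(\theta)=(R(\theta)+R(\theta+\pi))\Theta^\perp$, one coordinate of
$w(\theta)$, say the first, covers an interval of length at least
$c\,N^{-1/10}$ as $\theta$ runs through $I$. Take a prime
$q\in[N^{1/9},2N^{1/9}]$ and choose $\theta\in I$ so that this coordinate is a
reduced fraction with denominator $q$. Starting from an integer point nearest to
$a_j\Theta+s\sqrt{a_j}\,\Theta^\perp$, we can change its first coordinate by
less than $q$ and obtain $k_j$ with $\Vert k_j\cdot w(\theta)\Vert\leq1/q$. Both
$1/q$ and $q/\sqrt{a_j}$ are at most $t_j^2$, so (\ref{c2}) and (\ref{c3}) hold.

\noindent\emph{Case 3:} (b) holds.

\noindent Fix $\theta$ and $s\neq0$ with $G_\theta(s)=0$. Since
$G_{\theta+\pi}=-\overline{G_\theta}$, we may assume that $\ell(\theta+\pi)=0$.
We apply (\ref{dioph}) to the monomials $q^2\,\Theta\cdot u$ and
$q\,\Theta^\perp\cdot u$, where $u$ is one of $(1,0)$, $(0,1)$, $v(\theta)$,
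$w(\theta)$. For infinitely many $q$ we obtain integer vectors
\[
k'=q^2\Theta+\mathcal{O}(q^{-\beta})\ ,\qquad
k''=q\,\Theta^\perp+\mathcal{O}(q^{-\beta})\ ,
\]
whose inner products with $v(\theta)$ and $w(\theta)$ are within
$\mathcal{O}(q^{-\beta})$ of integers. Let $N:=\lceil q^{4+\beta}\rceil$ and
$\kappa:=\beta/50$. Put $k_j:=m_jk'+m_j'k''$, where $m_j$ and $m_j'$ are
integers nearest to $a_j/q^2$ and $s\sqrt{a_j}/q$. Both are
$\mathcal{O}(q^{\beta/2})$, so the left side of (\ref{c3}) is
$\mathcal{O}(q^{-\beta/2})$, while
\[
k_j\cdot\Theta=a_j+\mathcal{O}(q^2)\ ,\qquad
k_j\cdot\Theta^\perp=s\sqrt{a_j}+\mathcal{O}(q)\ .
\]
From $N\leq q^5$ we get $t_j\geq q^{-\beta/10}$. Hence
$q/\sqrt{a_j}\leq q^{-\beta/4}t_j^{-1/2}\leq t_j^2$ and
$q^{-\beta/2}\leq t_j^2$, which proves (\ref{c2}) and (\ref{c3}).

We now prove (\ref{kbounds}). Changing sign if necessary, let
$k=k_j+\sum_{i>j}\varepsilon_ik_i$. Since $\sqrt{a_{j+1}/a_j}=t_j^2$, it follows
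from (\ref{c2}) that
\[
k=a\,\Theta+s'\sqrt a\ \Theta^\perp\ ,\qquad
a=a_j\left(1+\mathcal{O}(t_j^2)\right)\ ,\qquad s'=s+\mathcal{O}(t_j^2)\ .
\]
By (\ref{c1}) we may use Lemma \ref{asym} with $Y=a^{1/10}$, and
$1/Y\leq t_j^2$. In Case 1 we have $\mathcal{M}=0$. In the other cases
(\ref{c3}) gives
$\Vert k\cdot v\Vert+\Vert k\cdot w\Vert+|G_\theta(s')|\leq c\,t_j^2$. As
$s\neq0$, (\ref{aligned}) then shows that $|\mathcal{M}|\leq c\,t_j^2$. Therefore
\[
|\widehat{\chi_C}(k)|\leq c\ a_j^{-3/2}t_j^2=c\ N^{-3/4}t_j^{1/2}
\leq c\ N^{-3/4}\log^{-5}N\ .
\]

By van der Corput's lemma, each curved arc contributes
$\mathcal{O}(a^{-1/2})$ to the integral in (\ref{kbounds}). A side with unit
direction $u$ contributes at most $1/|k\cdot u|$. If $u=\pm\Theta^\perp$, then
$|k\cdot u|=|s'|\sqrt a\geq c\sqrt a$. Otherwise (\ref{c1}) gives
$|k\cdot u|\geq c\,aN^{-1/10}-c_1\sqrt a\geq\sqrt a$. Since
$a^{-1/2}\leq N^{-1/5}$, the lemma is proved.
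\end{proof}

For the second step we use the partial colouring method. We call a family of
sets \emph{quadratic} if it cuts at most $c_0m^2$ different subsets out of any
$m\geq1$ points. In the next two lemmas the constants depend only on $c_0$.

The translates of a planar convex body $C$ form a quadratic family. Indeed,
given $m$ points $x_i$ and finitely many translations $t$, we can enlarge $C$ to
a strictly convex body without changing any of the relations $x_i\in C+t$. Then
the curves $x_i-\partial C$ meet pairwise in at most two points, and they divide
the plane into $\mathcal{O}(m^2)$ faces, edges and vertices.

We quote two results.

\medskip

\noindent\emph{Packing lemma} (D. Haussler \cite{Hau}; see
\cite[Chapter 5]{MatBook}). Let $1\leq r\leq m$. If the members of a quadratic
family on $m$ points differ pairwise in at least $r$ points, then there are at
most $c\,(m/r)^2$ of them.

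\medskip

\noindent\emph{Partial colouring lemma} (S. Lovett and R. Meka
\cite[Theorem 4]{LM}, after rescaling and letting their approximation parameter
tend to zero). Let $y\in[0,1]^m$. Let finitely many vectors
$V_j\in\mathbb{R}^m$ and thresholds $\lambda_j\geq0$ satisfy
$\sum_j\exp(-\lambda_j^2/16)\leq m/16$. Then there is $y'\in[0,1]^m$, with at
least $m/2$ coordinates in $\{0,1\}$, such that
$|(y'-y)\cdot V_j|\leq\lambda_j|V_j|$ for every $j$.

\medskip

For a function $y$ on a finite set we write $y(B):=\sum_{x\in B}y(x)$. Part (1)
of the next lemma is essentially Matou\v{s}ek's theorem \cite{Mat}. Part (2) is
the refinement we need, and its proof follows his chaining argument.

\begin{lemma}
\label{round}Let $X$ have $M$ elements, let $\mathcal{F}$ and $\mathcal{F}'$ be
quadratic families on $X$, and let $y:X\rightarrow[0,1]$, with $y(X)$ an integer.

(1) If $y$ takes non-integer values at $m$ points, there is
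$z:X\rightarrow\{0,1\}$ with $z(X)=y(X)$ and $|z(B)-y(B)|\leq c\,m^{1/4}$ for
every $B\in\mathcal{F}$.

(2) Let $X$ be partitioned into $E$ blocks. Assume that the members of
$\mathcal{F}'$ have at most $V$ elements, and that each $B\in\mathcal{F}$ is the
disjoint union of some blocks and one member of $\mathcal{F}'$. Then there is
$z:X\rightarrow\{0,1\}$ with $z(X)=y(X)$ and
\[
|z(B)-y(B)|\leq c\left(M^{1/8}V^{1/4}+E^{1/4}\right)\qquad
\text{for every }B\in\mathcal{F}\ .
\]
\end{lemma}

\begin{proof}
We describe one step, which changes $y$ only on the set $Z$ of the $m$ points
where it is not an integer. Let $\mathcal{G}\ni\emptyset$ be a quadratic family
on $Z$ whose members have at most $V$ elements, and let at most $m/32$ further
subsets of $Z$ be declared \emph{protected}. We claim that $y$ can be made
integral on at least half of $Z$ so that its sums over the protected sets do not
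change, while its sum over each member of $\mathcal{G}$ changes by at most
\begin{equation}
c\ m^{1/8}\min(V,\sqrt m)^{1/4}\ . \label{step}
\end{equation}

For $i\geq0$ let $\mathcal{G}_i\ni\emptyset$ be a maximal subfamily whose
members differ pairwise in at least $2^i$ points. Then
$\mathcal{G}_0=\mathcal{G}$, and $\mathcal{G}_i=\{\emptyset\}$ when
$2^i>\min(V,m)$. For $2^i\leq\min(V,m)$ and $B\in\mathcal{G}_i$, choose
$B^*\in\mathcal{G}_{i+1}$ differing from $B$ in fewer than $2^{i+1}$ points, and
call $\chi_B-\chi_{B^*}$ a vector of level $i$. The characteristic function of
any member of $\mathcal{G}$ is a sum of such vectors, one from each level.

Put $u_i:=2^i/\sqrt m$. By the packing lemma there are at most $c\,m\,u_i^{-2}$
vectors of level $i$. Let $H$ be a large constant. We give these vectors the
threshold $Hu_i^{-1/4}$ if $u_i\leq H$, and the threshold $0$ otherwise. Since
$e^{-x}\leq120\,x^{-5}$, their contribution to the sum in the partial colouring
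lemma is at most
\[
c\,m\Big(\sum_{u_i\leq H}H^{-10}u_i^{1/2}+\sum_{u_i>H}u_i^{-2}\Big)
\leq\frac{c_1\,m}{H^2}\leq\frac m{32}\ .
\]
The protected sets get the threshold $0$ and contribute at most $m/32$. So the
partial colouring lemma applies, and the sum over a member of $\mathcal{G}$
changes by at most
\[
\sum_{2^i\leq\min(V,H\sqrt m)}Hu_i^{-1/4}\,2^{(i+1)/2}
=\sqrt2\,H\,m^{1/8}\sum_{2^i\leq\min(V,H\sqrt m)}2^{i/4}\ .
\]
This proves (\ref{step}).

To prove (1), we repeat the step as long as $m\geq32$, taking for $\mathcal{G}$
the traces of $\mathcal{F}$ on $Z$ (and $\emptyset$), with $V=m$, and protecting
$Z$. The number $m$ is at least halved each time, so the errors are dominated by
a geometric series. The fewer than $32$ remaining values have an integer sum,
and we round them so as to preserve it.

To prove (2), we repeat the step as long as $m\geq32E$, using the traces of
$\mathcal{F}'$ and protecting the traces of the blocks. This preserves $y(X)$
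and changes each $y(B)$, $B\in\mathcal{F}$, by at most $c\,M^{1/8}V^{1/4}$ in
total. Then we apply (1).
\end{proof}

The next lemma is the standard transference by repeated halving, see
\cite[Chapter 1]{MatBook}.

\begin{lemma}
\label{approx}Let $\mu$ be a probability measure with bounded density on
$[0,1)^2$. Let $\mathcal{F}$ be a quadratic family of Borel subsets of $[0,1)^2$
such that the area of the $\varepsilon$-neighbourhood of $\partial B$ tends to
zero with $\varepsilon$, uniformly in $B\in\mathcal{F}$. For every $M\geq1$
there is a set $X$ of $M$ points with
\[
|\card(X\cap B)-M\mu(B)|\leq c\ M^{1/4}\qquad
\text{for every }B\in\mathcal{F}\ .
\]
\end{lemma}

\begin{proof}
Split $[0,1)^2$ into sufficiently small equal squares, and place $2^rM$ points
so that each square receives its share according to $\mu$, up to one point. If
$r$ is large, the proportion of points in each $B\in\mathcal{F}$ is within $1/M$
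of $\mu(B)$. Lemma \ref{round}(1) with $y\equiv1/2$ selects exactly half of a
set of $2^iM$ points and changes these proportions by at most
$c\,(2^iM)^{-3/4}$. We do this for $i=r,\ldots,1$ and add the errors.
\end{proof}

For $t\in\mathbb{R}^2$ let $C_t:=(C+t)\cap[0,1)^2$. For each $t$, only boundedly
many of the sets $C_{t+m}$, $m\in\mathbb{Z}^2$, are non-empty. So Lemma
\ref{approx}, applied to Lebesgue measure and the family $\{C_t\}$, gives
(\ref{upper}).

\medskip

\begin{proof}[Proof of Proposition \ref{small}]
Let $N$ be large and as in Lemma \ref{freq}. Put $\delta:=\log^{-1/40}N$ and
\[
f(x):=\prod_{j=1}^n\left(1+\cos(2\pi k_j\cdot x)\right)\ .
\]
Since $|k_{j+1}|\leq4t_1^4|k_j|$, no non-trivial combination of the $k_j$ with
coefficients in $\{0,\pm1,\pm2\}$ vanishes. Hence $d\mu:=f\,dx$ is a probability
measure on $[0,1)^2$. The Fourier coefficients of $f$ are non-negative and their
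sum is $2^n\leq\log N$. Its frequencies have modulus at most
$4N^{1/2}\log^{-10}N$. Using (\ref{kbounds}) we obtain, for every $t$,
\begin{equation}
\left|\int_{C+t}f\ dx-|C|\right|\leq c\ N^{-3/4}\log^{-4}N \label{mass}
\end{equation}
and
\begin{equation}
\int_{\partial C+t}f\ dz\leq c\ ,\qquad|\nabla f|\leq N^{1/2}\ . \label{edge}
\end{equation}
For $|u|\leq1$ we have
\[
1+\frac u2-\sqrt{1+u}=\frac{u^2/4}{1+u/2+\sqrt{1+u}}\geq\frac{u^2}{12}\ ,
\]
so that
$\sqrt{1+\cos x}\leq\frac{23}{24}+\frac12\cos x-\frac1{24}\cos2x$. Therefore
\begin{equation}
\int_{\mathbb{T}^2}\sqrt f\ dx\leq\left(\frac{23}{24}\right)^n\leq\delta\ ,
\label{root}
\end{equation}
because $5^n\geq c\log N/\log\log N$ and $\log(24/23)/\log5>1/40$.

We split $[0,1)^2$ into half-open squares of side
$h:=1/\lceil\delta^{-1/3}N^{1/2}\rceil$. A square $Q$ is \emph{heavy} if
$\mu(Q)\geq h^2/\delta$. There are at most $\delta h^{-2}\leq c\,\delta^{1/3}N$
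heavy squares. Let $U$ be the union of the other squares. By (\ref{edge}) we have
$f\leq2/\delta$ on $U$, and then (\ref{root}) gives
\begin{equation}
\mu(U)\leq\sqrt{2/\delta}\int_{\mathbb{T}^2}\sqrt f\ dx\leq\sqrt{2\delta}\ .
\label{light}
\end{equation}

Let $C_t'$ be what remains of $C_t$ after removing every square whose four
vertices lie in $C+t$. Its points are within $2h$ of $\partial C+t$. Cut this
curve into $\mathcal{O}(1/h)$ arcs of length between $h$ and $2h$. The
$2h$-neighbourhood of such an arc has area $\mathcal{O}(h^2)$, and by
(\ref{edge}) the values of $f$ there exceed its mean over the arc by at most
$4$. Adding up and using (\ref{edge}) again, we find
\begin{equation}
\mu(C_t')\leq c\ h\ . \label{layer}
\end{equation}

Whether a point belongs to $C_t'$ is determined by the position, relative to
$C+t$, of that point and of the four vertices of its square. So the sets $C_t$,
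$C_t'$ ($t\in\mathbb{R}^2$) and $U$ form a quadratic family, with $c_0$
independent of $N$. Their boundaries lie in the union of the grid lines and a
translate of $\partial C$. Let $K:=\lceil\delta^{-2/27}\rceil$ and $M:=KN$, and
let $X$ be the set which Lemma \ref{approx} provides for this family and $\mu$.

We partition $X$ as follows. The points in a heavy square form one block, and
each point of $X\cap U$ is a block by itself. By (\ref{light}) the number of
blocks is
\[
E\leq c\,\delta^{1/3}N+M\sqrt{2\delta}+c\,M^{1/4}\leq c_1\,\delta^{1/3}N\ .
\]
Each $X\cap C_t$ is the disjoint union of some blocks and of $X\cap C_t'$. By
(\ref{layer}), the latter set has at most $V:=c\,K\delta^{1/3}N^{1/2}$ elements.
Lemma \ref{round}(2), with $y\equiv1/K$, now yields a set $\mathcal{P}\subset X$
of exactly $N$ points such that, for every $t\in\mathbb{R}^2$,
\begin{align*}
|\card(\mathcal{P}\cap C_t)-N\mu(C_t)|
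&\leq c\left(K^{-1}M^{1/4}+M^{1/8}V^{1/4}+E^{1/4}\right)\\
&\leq c_1\,N^{1/4}\left(K^{-3/4}+K^{3/8}\delta^{1/12}\right)
\leq c_2\,N^{1/4}\delta^{1/18}\ .
\end{align*}
We add these estimates over the boundedly many non-empty sets $C_{t+m}$,
$m\in\mathbb{Z}^2$, and use (\ref{mass}). This gives
\[
|D_C(t)|\leq c\ N^{1/4}\left(\delta^{1/18}+\log^{-4}N\right)
\leq c_1\ N^{1/4}\log^{-1/720}N
\]
for every $t$.
\end{proof}

Theorem \ref{main} is now proved, and we turn to the examples.

\medskip

\begin{proof}[Proof of Corollary \ref{examples}]
The half-disc and the Reuleaux polygons belong to $\mathfrak{C}$. For each of
them there is $R_0>0$ such that, for every $\theta\notin\Sigma$, one of
$R(\theta)$, $R(\theta+\pi)$ equals $R_0$ and the other is zero. So condition
(a) of Lemma \ref{types} fails.

If $R^+(\theta)=R^-(\theta)$, then $|G_\theta(s)|=\sqrt{R_0}$. Otherwise
$G_\theta(s)=F(R_0,\pm s)-\overline{F(R_0,\mp s)}$, and by (\ref{fresnel})
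\[
|F(R_0,s)|^2-|F(R_0,-s)|^2
=2R_0\int_0^{s\sqrt{R_0}}\cos\left(\pi y^2-\frac\pi4\right)dy\ .
\]
For $y>0$ the integrand changes sign at $y^2=3/4,\,7/4,\ldots$ Its integral over
the first interval of constant sign exceeds $1/2$. The following integrals
alternate in sign and decrease in modulus, and the first of them has modulus at
most $2/(\pi\sqrt3)<1/2$. Hence the right side, which is odd in $s$, vanishes
only at $s=0$. Condition (b) fails too, and these bodies are forcing.

For the outer parallel body of a Reuleaux polygon at distance $\varepsilon$, the
radii $R_0$ and $0$ become $R_0+\varepsilon$ and $\varepsilon$. Since
$F(R,s)=\sqrt R\,F(1,s\sqrt R)$, we get
$|G_\theta(s)|\geq c\sqrt{R_0+\varepsilon}-c_1\sqrt\varepsilon$ with absolute
constants. This is positive for small $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ovals}]
The function $R(\theta)-R(\theta+\pi)$ extends continuously to all $\theta$, and
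it changes sign when $\pi$ is added to $\theta$. So it has a zero, condition (a)
holds, and Proposition \ref{small} applies.
\end{proof}

The proof of Proposition \ref{lower} uses no property of $C$ other than
(\ref{decay}). Together with Proposition \ref{small}, this gives a converse to
Lemma \ref{bohr}.

\begin{corollary}
A body $C\in\mathfrak{C}$ satisfies (\ref{decay}) on some Bohr set if and only
if $C\notin\mathfrak{R}$.
\end{corollary}

\bigskip

We have not tried to optimize the exponent $1/720$, and we do not know the true
order of $\Delta_2(C,N)$ for a smooth body. Our arguments do not cover bodies
with two parallel sides, for which (\ref{aligned}) would contain two large terms
with different phases. We also do not know whether, for $d\geq3$, the translates
of some convex body force discrepancy of order $N^{(d-1)/(2d)}$ in
$\mathbb{T}^d$.

\end{document}
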